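\documentclass{article}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rf}{\operatorname{rf}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\proof}{\smallskip\textbf{Proof. }}
\makeatletter
\renewcommand{\section}{\@startsection{section}{1}{0mm}{1.5\baselineskip}{0.5\baselineskip}{\large\bf\centering}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{5mm}{0.5\baselineskip}{-0.5em}{\bf}}
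\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{5mm}{0.5\baselineskip}{-0.5em}{\bf}}
\makeatother

\begin{document}

\begin{center}
{\Large\bf On Golyshev's extremality conjecture\\ for mirrors of Fano manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove Golyshev's conjecture that the Picard--Fuchs equation of a Laurent polynomial mirror to a Fano manifold $X$ is extremal or of low ramification. More precisely, it is extremal if $\dim X$ is odd, and its ramification defect is smaller than $h^{m,m}(X)$ if $\dim X=2m$. The proof applies the theory of weights to the quantum connection of $X$.
\end{abstract}

\section{Introduction}

Counting rational curves through a point of a Fano manifold $X$ produces a power series, the regularized quantum period of $X$. In the simplest form of mirror symmetry one asks for a Laurent polynomial $f$ in $\dim X$ variables such that the coefficients of this series are the constant terms of the powers of $f$. V.~Golyshev \cite{Go} proposed to classify Fano manifolds through the differential equations of such series. The idea was developed into a programme by T.~Coates, A.~Corti, S.~Galkin, V.~Golyshev and A.~Kasprzyk \cite{CCGGK}.

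For this programme one has to know what distinguishes the Picard--Fuchs equations of mirrors from those of other Laurent polynomials. The total ramification of a non-trivial irreducible local system on a punctured sphere is at least twice its rank. The difference is called the ramification defect, and a local system of defect zero is called extremal. Golyshev conjectured that the Picard--Fuchs equation of a mirror of a Fano manifold is extremal or of low ramification (see \cite[Sec.~5]{CCGGK} and, for this formulation, \cite[Sec.~4]{CKP}).

The evidence comes from computations. The equations of all Fano threefolds are extremal, while the blow-up of $\bP^2$ at a point has defect one \cite{CCGGK}. In dimension four the defect is zero or one in the examples of \cite{CGKS}, and it is at most three for the 575 equations examined in \cite{CKP}.

There is also a structural reason to expect such behaviour. As in \cite{Go}, one passes by the Fourier transform from the Picard--Fuchs equation to a subquotient $M$ of the quantum connection. The defect becomes the number of Jordan blocks of size one in the monodromy of $M$ at the origin. For the whole quantum connection these blocks correspond, by the hard Lefschetz theorem, to primitive classes in the middle of the even cohomology. In odd dimension there are none. This settles the question when $M$ is a direct summand. However, the quantum connection is not known to be completely reducible, and the sizes of Jordan blocks are not inherited by subquotients.

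We get around this by an arithmetic argument. An irreducible overconvergent $F$-isocrystal on a curve is pure, by the work of T.~Abe \cite{Ab}, and the local monodromy of a pure isocrystal is governed by the eigenvalues of Frobenius. S.~Bai, D.~Pomerleano and P.~Seidel \cite{BPS} conjectured that the quantum connection has an overconvergent Frobenius structure whose constant term is given by a $p$-adic Gamma class. They proved this for toric Fano manifolds and Grassmannians; the case of $\bP^1$ goes back to B.~Dwork \cite{Dw}. We need such a structure for an arbitrary Fano manifold, but of its constant term we need only the eigenvalues. In Section~\ref{Sec:Frob} we derive this much from the Riemann--Roch theorem of A.~Givental and V.~Tonita in quantum $K$-theory \cite{GT}, together with a bound for the radius of convergence.

In Section~\ref{Sec:Sub} this bound is used to show that for large $p$ all subisocrystals stable under Frobenius are algebraic. It follows that \emph{for any Fano manifold and any irreducible subquotient of its quantum connection, the sizes of the Jordan blocks at the origin all have the same parity} (Theorem~\ref{Th:Parity}).

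\smallskip

The outcome is the following statement (Theorem~\ref{Th:Main}). \emph{Let $f$ be a Laurent polynomial mirror to a Fano manifold $X$ of dimension $n$. If $n$ is odd, the Picard--Fuchs equation of $f$ is extremal. If $n=2m$, it is irreducible and its ramification defect is at most $h^{m,m}(X)-1$.} Theorem~\ref{Th:General} is a version for Fano manifolds for which no mirror is known.

\medskip

\textbf{Remark.} Two ideas in Section~\ref{Sec:Frob} have precedents. The relation between Frobenius structures and the cancellation of poles at roots of unity appears in the work of A.~Smirnov \cite{Sm} and of P.~Koroteev and A.~Smirnov \cite{KS} on quiver varieties. Lemma~\ref{Lem:Confluence} is a two-point version of the confluence theorem of T.~Milanov and A.~Roquefeuil \cite{MR}.

\section{Background and notation}

\subsection{Quantum connection.}

Let $X$ be a complex Fano manifold of dimension $n$, and put $H=H^{\mathrm{even}}(X,\bQ)$. Let $\mu$ be the operator which acts on $H^{2k}$ as multiplication by $k$, and let $N$ be the cup product with $c_1=c_1(X)$. For $d\geq1$ denote by $\cM_d$ the moduli stack of two-pointed stable maps of genus zero and anticanonical degree $d$. Its virtual dimension is $n+d-1$. Let $\mathcal L$ be the cotangent line at the first marked point, and let $\psi=c_1(\mathcal L)$.

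Let $U(x)$ be the small quantum multiplication by $c_1$, where curves of degree $d$ are counted with weight $x^d$. It is a polynomial in $x$, and $U(0)=N$. The \emph{quantum connection} is $\nabla=D+U(x)$, where $D=x\frac{d}{dx}$. Its standard fundamental solution is
\begin{align*}
J(x)=1+\sum_{d\geq1}x^dJ_d,\qquad J_d(a)=\ev_{1*}\Big(\frac{\ev_2^*a}{1-\psi}\cap[\cM_d]^{\vir}\Big),
\end{align*}
which satisfies
\begin{align}\label{Eq:J}
J\circ\nabla=(D+N)\circ J.
\end{align}
The operators $U$ and $J$ are given by algebraic correspondences. Hence they preserve the subring $H_{\mathrm{Hdg}}\subset H$ of Hodge classes.

\subsubsection{Unipotent modules.}\label{Sub:Unip}

Let $\mathcal K$ be a differential field of characteristic zero with derivation $D$ and algebraically closed field of constants $k$. Assume that $Dy=1$ has no solution in $\mathcal K$. Consider modules of the form $(V\otimes_k\mathcal K,\,D+N)$, where $N$ is a nilpotent endomorphism of $V$. Their Galois group is a quotient of the additive group. Therefore their submodules are given by $N$-invariant subspaces of $V$, and horizontal maps between them are constant. We will apply this to formal Laurent series and to meromorphic functions on a $p$-adic annulus.

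In particular, by \eqref{Eq:J}, a subquotient $M$ of $(H\otimes\bC(x),\nabla)$ determines a subquotient of $(H\otimes\bC,N)$. The Jordan blocks of $N$ on the latter will be called the \emph{Jordan blocks of $M$}. They are the Jordan blocks of the monodromy of $M$ at $x=0$.

\subsubsection{Quantum period.}

The \emph{quantum period} $G(x)=\sum g_dx^d$ is the component of $J(x)1$ in $H^0$. The \emph{regularized quantum period} is $\wh G(t)=\sum d!\,g_dt^d$.

By \eqref{Eq:J}, taking the $H^0$-component of $J(x)a$ transforms $\nabla$ into $D$. Hence the differential module over $\bC(x)$ generated by $G$ is a subquotient of $H_{\mathrm{Hdg}}\otimes\bC(x)$.

\subsection{Mirrors and ramification.}

Let $f$ be a complex Laurent polynomial in $n$ variables whose Newton polytope contains a neighbourhood of the origin. Its period $\pi_f(t)$ is the generating series of the constant terms of the powers $f^d$. The \emph{Picard--Fuchs operator} $L_f$ is the differential operator over $\bC(t)$ of minimal order which annihilates $\pi_f$. We call $f$ a \emph{mirror} of $X$ if $\pi_f=\wh G$.

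For a local system $\bV$ on the complement of a finite set in $\bP^1$, with local monodromies $T_s$, put $\rf\bV=\sum_s\rk(T_s-1)$. The \emph{ramification defect} is $\rf\bV-2\rk\bV$. Following \cite{CCGGK}, we call $\bV$ \emph{extremal} if it is irreducible, non-trivial and of defect zero. We use the same terms for a Fuchsian differential module and for its local system of solutions.

\subsection{Quantum $K$-theory.}\label{Sub:K}

Let $K$ be the topological group $K^0(X)$ modulo torsion. We regard it as a lattice in $H$ by means of the Chern character. Put
\begin{align*}
S(Q,q)=1+\sum_{d\geq1}Q^dS_d(q),\qquad S_d(q)a=\ev_{1*}\Big(\frac{\mathcal O^{\vir}_{\cM_d}\otimes\ev_2^*a}{1-q\mathcal L}\Big),
\end{align*}
where the direct image is taken in $K$-theory \cite{Lee}. In a basis of $K$ the entries of $S_d(q)$ are rational functions. Their poles are roots of unity, and their Taylor series at $q=0$ have integer coefficients. The WDVV equation gives the unitarity relation
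\begin{align}\label{Eq:Unitary}
S(Q,q)^{-1}=S(Q,0)^{-1}S(Q,q^{-1})^*,
\end{align}
where the adjoint is taken with respect to $\chi(X,a\otimes b)$ (see \cite[Sec.~2]{IMT}).

A power series in $Q$ will be called \emph{regular} at a value of $q$ if none of its coefficients has a pole there.

\subsubsection{Expansion at $q=1$.}\label{Sub:Divisor}

The columns of $S$ are the derivatives of the $K$-theoretic $J$-function at zero input. Their expansions in $z=\log q$ form a basis of a tangent space $\mathcal T$ to the Lagrangian cone of fake quantum $K$-theory. By the divisor equation, $\mathcal T$ is invariant under $zQ\partial_Q-c_1$ (see \cite{GT}). In other words,
\begin{align}\label{Eq:Divisor}
S^{-1}\big(zQ\partial_QS-c_1S\big)\quad\text{is regular at }z=0.
\end{align}

\subsubsection{Expansion at a root of unity.}\label{Sub:GT}

Let $\zeta$ be a primitive $m$-th root of unity, $m\geq2$. We use $h=\log q^m$ as a local coordinate at $q=\zeta$. The function
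\begin{align*}
F_m(y,q)=\frac{1-q^{m^2}e^{my}}{(1-qe^y)(1-q^2e^y)\cdots(1-q^me^y)}
\end{align*}
expands to an element of $1+h\,\bQ(\zeta)[[y,h]]$. So there is a unique series $\eta_\zeta\in y\,\bQ(\zeta)[[y,h]]$ such that
\begin{align}\label{Eq:eta}
\eta_\zeta(y)-\eta_\zeta(y+h)=\log F_m(y,q).
\end{align}
Let $y_1,\dots,y_n$ be the Chern roots of $T_X^*$, and put $\Delta_\zeta=\exp\sum_i\eta_\zeta(y_i)$. Up to a scalar, this is the Euler--Maclaurin expansion of the product\footnote{Starting the product at $k=0$, as is sometimes done, changes $\Delta_\zeta$ by an invertible rational characteristic class which does not depend on $q$. Such a factor has no effect on the arguments below.}
\begin{align*}
\prod_{i=1}^n\prod_{k\geq1}\frac{1-q^{m^2k}e^{my_i}}{1-q^ke^{y_i}}.
\end{align*}

The Adams operation $\Psi^m$ acts on $H$ as $m^\mu$. One extends it by $Q\mapsto Q^m$ and $q\mapsto q^m$. The main theorem of \cite{GT} (see also \cite{To2}) says that the expansion at $\zeta$ of any value of the $J$-function, written in the variable $q^m$, lies in the module spanned by $\Delta_\zeta\Psi^m(\mathcal T)$. This module does not depend on the input, so it also contains the columns of $S$. With the notation $S^{(m)}=m^\mu Sm^{-\mu}$, this means that
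\begin{align}\label{Eq:GT}
S^{(m)}(Q^m,q^{m^2})^{-1}\,\Delta_\zeta^{-1}\,S(Q,q)\quad\text{is regular at }q=\zeta.
\end{align}

\subsection{Weights.}\label{Sub:Weights}

Let $p$ be a prime. We normalize the absolute value on $\ol\bQ_p$ by $|p|=1/p$. All $p$-adic analytic and meromorphic functions will be defined over finite extensions of $\bQ_p$. We fix an isomorphism of fields $\iota\colon\ol\bQ_p\to\bC$ and use it to identify the two fields.

Let $\cA$ be the ring of Laurent series in $\tau$ which converge on an annulus $\rho^{-1}<|\tau|<\rho$ for some $\rho>1$. An \emph{overconvergent $F$-isocrystal} on $\mathbf G_m$ over $\mathbb F_p$ is a finite free $\cA$-module $\cE$ with a connection, together with a horizontal isomorphism from its pull-back under $\tau\mapsto\tau^p$ to $\cE$. We will use two facts.

\smallskip

\textbf{1.} An irreducible overconvergent $F$-isocrystal is $\iota$-pure of some real weight. This is a consequence of \cite{Ab}; see also \cite[Sec.~8]{GKU}.

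\smallskip

\textbf{2.} Let $\cE$ be $\iota$-pure of weight $w$. Assume that on an annulus $\rho^{-1}<|\tau|<1$ it has a basis in which the connection is $\tau\frac d{d\tau}+N$, with $N$ constant and nilpotent, and the Frobenius is a constant matrix. Then the eigenvalues of this matrix on the quotient $\Gr_j$ of the monodromy filtration of $N$ have complex absolute value $p^{(w+j)/2}$. See \cite[Sec.~10]{Cr} and \cite[Sec.~6.4]{Ke}.

\smallskip

Recall that a Jordan block of size $s$ contributes one dimension to each of $\Gr_{1-s},\Gr_{3-s},\dots,\Gr_{s-1}$.

\section{Construction of a Frobenius structure}\label{Sec:Frob}

\subsection{Notation.}

In this section $p$ is an odd prime. Choose $\varpi$ with $\varpi^{p-1}=p!$, so that $|\varpi|=p^{-1/(p-1)}$. Put $r=p^{-2/p^2}$. Then
\begin{align*}
r^p<|\varpi|<r^2<r.
\end{align*}
Write $\eps=1-q$ and $(q)_d=(1-q)\cdots(1-q^d)$. Let $\bD$ be the closed $p$-adic disc $|\eps|\leq r$. The only roots of unity in $\bD$ are the $p$-th roots of unity. On the circle $|\eps|=r$ we have
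\begin{align}\label{Eq:Circle}
|1-q^j|=r\ \text{ if }p\nmid j,\qquad |1-q^{pj}|=|j|\,r^p.
\end{align}
The letter $c$ denotes positive constants which depend only on $X$ and $p$.

\subsubsection{Lemma.}\label{Lem:Confluence}

{\it The matrix $\eps^{d}\,\eps^{\mu}S_d(q)\,\eps^{-\mu}$ is regular at $q=1$, and its value there is $J_d$. In particular, the pole of $S_d$ at $q=1$ has order at most $d+n$.}

\proof This is a dimension count, and we postpone it to Appendix A. $\blacksquare$

\subsubsection{Lemma.}\label{Lem:Denominators}

{\it Assume that $|1-q|<1$ and that $q$ is not a root of unity. Let $p^s$ be the largest power of $p$ not exceeding $d$. Then the coefficients of $Q^d$ in $S$ and in $S^{-1}$ have norm at most}
\begin{align*}
c\,|(q)_d|^{-1}\,|1-q^{p^s}|^{-n}.
\end{align*}

\proof By \eqref{Eq:GT} and Lemma~\ref{Lem:Confluence}, the pole of $S_d$ at a primitive $m$-th root of unity has order at most $\lfloor d/m\rfloor+n$, and there is no pole if $m>d$. Let $\Theta_d$ be the product of the cyclotomic polynomials of orders $1,\dots,d$. Then the entries of $(q)_d\,\Theta_d^n\,S_d$ in a basis of $K$ are polynomials. Their coefficients are integers, because the Taylor coefficients of $S_d$ are.

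A cyclotomic polynomial whose order is not a power of $p$ has absolute value one at $q$. Hence $|\Theta_d(q)|=|1-q^{p^s}|$, which gives the bound for $S$. This bound increases with $d$ and does not change under $q\mapsto q^{-1}$. Since $S(Q,0)^{-1}$ has integer coefficients, the bound for $S^{-1}$ follows from \eqref{Eq:Unitary}. $\blacksquare$

\subsection{Cancellation of poles.}

We take $m=p$ in \eqref{Eq:GT} and rescale the Novikov variable so that the expression acquires a limit at $q=1$. Put
\begin{align*}
u(q)=F_p(0,q)=\frac{1-q^{p^2}}{(q)_p},\qquad \log\frac{F_p(y,q)}{u(q)}=\sum_{k\geq1}\varphi_k(q)\,y^k.
\end{align*}
The $\varphi_k$ are rational functions over $\bQ$. The function $h=\log q^p$ is analytic on $\bD$, and its zeros are the $p$-th roots of unity, all of them simple. For $i\geq1$ put
\begin{align}\label{Eq:etai}
\eta_i(q)=-\sum_{k\geq\max(1,\,i-1)}\binom{k+1}{i}\frac{B_{k+1-i}}{k+1}\,\varphi_k(q)\,h^{k-i},
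\end{align}
where the $B_l$ are the Bernoulli numbers, with $B_1=-\frac12$. Finally, let
\begin{align*}
C(q)=\exp\sum_{i=1}^n\eta_i(q)\,(y_1^i+\dots+y_n^i).
\end{align*}

\subsubsection{Lemma.}\label{Lem:C}

{\it After multiplication by $\eps^i$, the terms of \eqref{Eq:etai} are analytic on $\bD$ and the series converges uniformly on $\bD$. Consequently, $\eps^\mu C(q)^{-1}\eps^{-\mu}$ is analytic on $\bD$. Its value at $q=1$ is the cup product with a class $\gamma$, which is a polynomial over $\bQ_p$ in the Chern classes of $X$ with constant term one.}

\proof Put $\ell_a(y)=\log\big(1-\frac a{1-a}(e^y-1)\big)$. Then
\begin{align*}
\sum_{k\geq1}\varphi_k(q)\,y^k=\sum_{\omega^p=1,\ \omega\neq1}\ell_{\omega q^p}(y)-\sum_{j=1}^{p-1}\ell_{q^j}(y).
\end{align*}
On $\bD$ we have $|1-\omega q^p|=|\varpi|$. So the only possible pole of $\varphi_k$ on $\bD$ is $q=1$, and its order is at most $k$. At a primitive $p$-th root of unity $\varphi_k$ vanishes, because $F_p=1$ there. Hence $\eps^i\varphi_kh^{k-i}$ is analytic on $\bD$ for $k\geq i-1$.

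Fix $\rho$ with $r^p<\rho<|\varpi|$. If $|\eps|=r$ and $|y|\leq\rho$, then $\big|\frac a{1-a}(e^y-1)\big|\leq\rho/|\varpi|<1$ for all the values of $a$ above. Therefore $|\varphi_k|\leq c\rho^{-k}$ on the circle $|\eps|=r$. On this circle $|h|=r^p$. The numerical coefficient in \eqref{Eq:etai} has absolute value at most $p(k+1)$. Thus the terms tend to zero uniformly on the circle, and by the maximum principle on $\bD$. $\blacksquare$

\subsubsection{Lemma.}\label{Lem:NoPole}

{\it The series $S^{(p)}\big(u(q)Q^p,q^{p^2}\big)^{-1}C(q)^{-1}S(Q,q)$ is regular at every primitive $p$-th root of unity $\zeta$.}

\proof We expand everything in $h$ at $\zeta$. Since $u(\zeta)=1$, we can write $u=e^{\lambda h}$ with $\lambda\in\bQ(\zeta)[[h]]$. The equation $\eta(y)-\eta(y+h)=y^k$ is solved by $-h^kB_{k+1}(y/h)/(k+1)$, where $B_{k+1}(\cdot)$ is the Bernoulli polynomial. Comparing \eqref{Eq:eta} with \eqref{Eq:etai} we get $\eta_\zeta(y)=-\lambda y+\sum_i\eta_iy^i$. Here the Taylor series of $\eta_i$ may be computed term by term, by Lemma~\ref{Lem:C}. As $\sum y_i=-c_1$, it follows that
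\begin{align*}
\Delta_\zeta=C\,e^{\lambda c_1}.
\end{align*}

Put $S'(Q)=S^{(p)}(Q,q^{p^2})$. Conjugating \eqref{Eq:Divisor} by $p^\mu$ and setting $z=ph$, we find that $(hQ\partial_Q-c_1)S'=S'A$, where $A$ is regular and $A\equiv-c_1$ modulo $Q$. We apply the operator $\exp\lambda(hQ\partial_Q-c_1)$ to $S'$ and obtain
\begin{align*}
e^{-\lambda c_1}S'(uQ)=S'(Q)B(Q),\qquad B=\exp\big(\lambda(hQ\partial_Q+A)\big)(1).
\end{align*}
In each degree in $Q$ the series for $B$ converges $h$-adically, because $c_1$ is nilpotent. So $B$ is regular. It is congruent to $e^{-\lambda c_1}$ modulo $Q$, and hence $B^{-1}$ is regular too. The series in the lemma equals $B(Q^p)^{-1}S'(Q^p)^{-1}\Delta_\zeta^{-1}S(Q,q)$, which is regular by \eqref{Eq:GT}. $\blacksquare$

\subsection{Passage to the limit.}

We now substitute $Q=\eps x$ and put $q=1$.

\subsubsection{Proposition.}\label{Prop:Frob}

{\it Let $\Phi_0=p^\mu\gamma$, and put
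\begin{align}\label{Eq:Phi}
\Phi(x)=J(x^p/p!)^{-1}\,\Phi_0\,J(x).
\end{align}

(i) The matrix $\Phi$ transforms $\nabla$ into its pull-back under $x\mapsto x^p/p!$.

\smallskip

(ii) The series $\Phi$ and $\Phi^{-1}$ converge for $|x|<r^2$.

\smallskip

(iii) The series $J$ and $J^{-1}$ converge for $|x|<|\varpi|$.}

\proof (i) This follows from \eqref{Eq:J} and the relation $\Phi_0N=pN\Phi_0$.

\smallskip

(ii) Consider the series
\begin{align}\label{Eq:R}
\sum_{d\geq0}R_d(q)\,x^d=\eps^\mu\,S^{(p)}\big(u\eps^px^p,q^{p^2}\big)^{-1}\,C(q)^{-1}\,S(\eps x,q)\,\eps^{-\mu}.
\end{align}
By Lemmas~\ref{Lem:C} and~\ref{Lem:NoPole}, the $R_d$ have no poles on $\bD$ except possibly at $q=1$. To study this point we conjugate each of the three factors by $\eps^\mu$. The third factor then tends to $J(x)$ by Lemma~\ref{Lem:Confluence}, and the second one tends to $\gamma$. For the first one put $q'=q^{p^2}$. At $q=1$ we have
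\begin{align*}
\frac{p\eps}{1-q'}=\frac1p,\qquad\frac{u\eps^p}{1-q'}=\frac{\eps^p}{(q)_p}=\frac1{p!}.
\end{align*}
So Lemma~\ref{Lem:Confluence}, applied to $q'$, shows that the first factor tends to $p^{-\mu}J(x^p/p!)^{-1}p^\mu$. Hence the $R_d$ are analytic on $\bD$, and $\sum R_d(1)x^d=p^{-\mu}\Phi(x)$.

Now let $|\eps|=r$. We use Lemma~\ref{Lem:Denominators}, formulas \eqref{Eq:Circle}, and the inequality $|e!|\geq|\varpi|^e\geq r^{pe}$. For $e=\lfloor d/p\rfloor$ we have
\begin{align*}
|(q)_d|=r^{d+(p-1)e}\,|e!|\geq r^{3d}.
\end{align*}
Therefore, for $d\geq1$, the coefficient of $x^d$ in $S(\eps x,q)$ has norm at most $c\,d^nr^{-2d}$. Further, for every $e\geq1$ we have
\begin{align*}
|(q')_e|=|e!|\,|1-q'|^e,\qquad|u\eps^p|=r^{1-p}\,|1-q'|.
\end{align*}
Therefore the coefficient of $x^{pe}$ in the first factor of \eqref{Eq:R} has norm at most $c\,e^nr^{-2pe}$. The matrices $C^{-1}$ and $\eps^{\pm\mu}$ are bounded on the circle. Thus $|R_d|\leq c\,d^{2n}r^{-2d}$ on the circle, and by the maximum principle also at $q=1$. So $\Phi$ converges for $|x|<r^2$.

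By (i), and since $\operatorname{tr}U(0)=0$, the determinant of $\Phi$ satisfies a linear differential equation of the first order without singular points. Hence it has no zeros, and $\Phi^{-1}$ converges on the same disc.

\smallskip

(iii) This is Dwork's trick. Equation \eqref{Eq:J} expresses $(d+\operatorname{ad}N)J_d$ through the preceding coefficients, and so $J$ has a positive radius of convergence. If $J$ converges for $|x|<\rho$, where $\rho<|\varpi|$, then by \eqref{Eq:Phi} it converges for $|x|<(\rho/p)^{1/p}$. Under iteration these radii tend to $|\varpi|$. The inverse is treated as in (ii). $\blacksquare$

\section{Subquotients of the quantum connection}\label{Sec:Sub}

In this section $H'$ stands for either $H$ or $H_{\mathrm{Hdg}}$. Both are preserved by $\Phi$. In the coordinate $\tau=x/\varpi$ the map $x\mapsto x^p/p!$ becomes $\tau\mapsto\tau^p$. Since $r^2>|\varpi|$, Proposition~\ref{Prop:Frob} shows that
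\begin{align*}
H^\dagger=(H'\otimes\cA,\ \nabla,\ \Phi^{-1})
\end{align*}
is an overconvergent $F$-isocrystal. The eigenvalues of $\Phi_0^{-1}$ on $H'$ are the numbers $p^{-k}$ for $0\leq k\leq n$, with multiplicities $\dim(H'\cap H^{2k})$.

\subsection{Choice of the prime.}\label{Sub:Prime}

We begin with an elementary estimate in the spirit of \cite{Cl} and \cite{Ba}.

\subsubsection{Lemma.}\label{Lem:Clark}

{\it Let a power series $\sum a_kv^k$ over $\ol\bQ$ satisfy a non-zero linear differential equation over $\ol\bQ(v)$, and let $\delta>0$. Then for all sufficiently large $p$, and for any embedding $\ol\bQ\subset\ol\bQ_p$, it converges for $|v|<p^{-\delta}$.}

\proof Passing to a common left multiple of the conjugate operators, we may assume that the equation is defined over $\bQ$. We get a finite recursion $P_0(k)a_k=\sum_{j\geq1}P_j(k)a_{k-j}$ with $P_j\in\bZ[k]$, where $P_0(k)\neq0$ for $k\geq k_0$. Hence $|a_k|$ is bounded by a constant multiple of $|P_0(k_0)\cdots P_0(k)|^{-1}$.

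For large $p$ every irreducible factor $P$ of $P_0$ keeps its degree and has simple roots modulo $p$. So $p^j$ divides $P(i)$ for at most $(k/p^j+1)\deg P$ integers $i$ between $k_0$ and $k$, and only $j=O(\log k)$ can occur. The valuation of the product is therefore at most $k\deg P_0/(p-1)+O(\log k)$. It remains to take $p$ so large that $\deg P_0/(p-1)<\delta$. $\blacksquare$

\medskip

By the Levelt--Turrittin theorem there are an integer $e$ and an invertible matrix $Y$ over $\ol\bQ((s^{-1}))$, where $s^e=x$, which identifies $(H',\nabla)$ at infinity with a direct sum of blocks
\begin{align}\label{Eq:NF}
D+\lambda_i(s)+a_i+N_i.
\end{align}
Here $\lambda_i\in s\,\ol\bQ[s]$, $a_i\in\ol\bQ$, and the $N_i$ are constant nilpotent matrices. We may assume that the pairs $(\lambda_i,\ a_i\bmod\frac1e\bZ)$ are distinct. The entries of $Y$ satisfy linear differential equations over $\ol\bQ(s)$.

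From now on we fix a prime $p\geq11$ so large that $Y$ converges for $p^{1/4}<|x|<\infty$, which is possible by Lemma~\ref{Lem:Clark}. We also require $e$ and the leading coefficients of the non-zero differences $\lambda_i-\lambda_j$ to be $p$-adic units.

\subsection{Algebraicity.}

A subobject of $H^\dagger$ is defined a priori only near the circle $|x|=|\varpi|$. The Frobenius structure allows us to continue it to the whole line.

\subsubsection{Lemma.}\label{Lem:Algebraic}

{\it Every sub-$F$-isocrystal of $H^\dagger$ is induced by a differential submodule of $H'\otimes\ol\bQ_p(x)$. The corresponding $N$-invariant subspace of $H'\otimes\ol\bQ_p$ is invariant under $\Phi_0$.}

\proof We regard the subobject as a map $\sigma$ from an annulus around $|x|=|\varpi|$ to a Grassmannian of $H'$. We must show that the ratios of its Pl\"ucker coordinates extend to meromorphic functions on $\bP^1$. All extensions of $\sigma$ will be invariant under $\nabla$ by analytic continuation.

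\smallskip

\textit{1. Extension to a disc.} On the part of the annulus where $|x|<|\varpi|$, the matrix $J$ identifies $\nabla$ with $D+N$. By Section~\ref{Sub:Unip} we have $\sigma(x)=J(x)^{-1}V$ there, for some $N$-invariant subspace $V$. This formula extends $\sigma$ to a disc $|x|<\rho$ with $\rho>|\varpi|$. Stability under Frobenius means that $\Phi_0V=V$. By \eqref{Eq:Phi}, near the origin we get
\begin{align}\label{Eq:sigma}
\sigma(x^p/p!)=\Phi(x)\,\sigma(x).
\end{align}

\textit{2. Enlarging the disc.} The right side of \eqref{Eq:sigma} is meromorphic for $|x|<\min(\rho,r^2)$. It is invariant under multiplication of $x$ by $p$-th roots of unity, because this is true near the origin. So it is a meromorphic function of $x^p/p!$, and $\sigma$ extends to the disc of radius $p\min(\rho,r^2)^p$.

Replacing $\rho$ by $p\rho^p$ raises the ratio $\rho/|\varpi|>1$ to the $p$-th power. Hence after finitely many steps we reach the radius
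\begin{align*}
p\,r^{2p}=p^{1-4/p}>p^{1/2}.
\end{align*}

\textit{3. Extension to infinity.} Consider the annulus $p^{1/4}<|s|^e<p^{1/2}$, on which both $\sigma$ and $Y$ are defined. The modules $D+\lambda_i+a_i$ of rank one are pairwise non-isomorphic over its field of meromorphic functions. Indeed, a non-zero meromorphic solution of
\begin{align*}
Dy=(\lambda_i-\lambda_j+a_i-a_j)\,y
\end{align*}
has no poles, so it is a Laurent series in $s$. For the Gauss norm on any circle in the annulus we have $|Dy|\leq|y|$. If $\lambda_i\neq\lambda_j$, the right side has norm greater than $|y|$, which is impossible. If $\lambda_i=\lambda_j$, then $y$ is a monomial and $a_i-a_j\in\frac1e\bZ$. Hence $i=j$.

It follows that the submodule $Y^{-1}\sigma$ is the direct sum of its intersections with the blocks \eqref{Eq:NF}. By Section~\ref{Sub:Unip} these intersections are constant subspaces. So $\sigma$ extends meromorphically to the disc $|s|^e>p^{1/4}$, including $s=\infty$. A meromorphic function on the projective line is rational. Thus $\sigma$ is rational in $s$, and being a function of $x$ near the origin, it is rational in $x$. $\blacksquare$

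\subsection{Parity.}

We can now transfer the consequences of purity to the complex quantum connection.

\subsubsection{Theorem.}\label{Th:Parity}

{\it Let $X$ be a Fano manifold of dimension $n$, and let $M$ be an irreducible subquotient of $(H'\otimes\bC(x),\nabla)$.

\smallskip

(i) The sizes of the Jordan blocks of $M$ all have the same parity.

\smallskip

(ii) If $M$ has a block of size $n+1$, then the number of its blocks of odd size is at most $\dim(H'\cap H^n)$.}

\proof Choose a Jordan--H\"older filtration of the $F$-isocrystal $H^\dagger$. By Lemma~\ref{Lem:Algebraic} it comes from a filtration of $H'\otimes\bC(x)$, and $M$ is a subquotient of one of the successive quotients. Let $\cE$ be the corresponding irreducible $F$-isocrystal, and let $E$ be the corresponding subquotient of $H'\otimes\bC$. On an annulus just inside the circle $|\tau|=1$, the matrix $J$ identifies $\cE$ with the constant object $(E,\,D+N,\,\Phi_0^{-1})$.

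By Section~\ref{Sub:Weights}, $\cE$ is pure of some weight $w$, and the eigenvalues of $\Phi_0^{-1}$ on $\Gr_jE$ have complex absolute value $p^{(w+j)/2}$. These eigenvalues are among $1,p^{-1},\dots,p^{-n}$. Hence
\begin{align*}
\Gr_jE\neq0\quad\Longrightarrow\quad w+j\in\{0,-2,\dots,-2n\}.
\end{align*}
So $w$ is an integer, and all Jordan blocks of $N$ on $E$ have size congruent to $w+1$ modulo $2$. If there is a block of size $n+1$, then $j=\pm n$ both occur, and $w=-n$. In this case the only possible eigenvalue of $\Phi_0^{-1}$ on $\Gr_0E$ is $p^{-n/2}$, and so $\dim\Gr_0E\leq\dim(H'\cap H^n)$. The left side is the number of blocks of odd size.

It remains to see that the blocks of $M$ are among those of $E$. The map $\tau\mapsto\tau^p$ is a finite \'etale Galois covering of annuli in characteristic zero, so it pulls semisimple connections back to semisimple connections. Hence the largest semisimple subconnection of $\cE$ is stable under Frobenius, and therefore equals $\cE$. Thus, after extension of scalars to the field of fractions of $\cA$, the module $M$ becomes a direct summand of $\cE$. We restrict to the inner annulus and apply Section~\ref{Sub:Unip}. This shows that the nilpotent operator attached to $M$ is a direct summand of $(E,N)$. $\blacksquare$

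\section{Ramification}

\subsection{Fourier transform.}

Let $\cD=\bC[\kappa]\langle\partial_\kappa\rangle$. The Fourier transform identifies it with $\bC[x]\langle\partial_x\rangle$ by $\kappa=\partial_x$ and $\partial_\kappa=-x$. We recall some standard facts (see \cite{Ma}, \cite{Sa}).

Consider a holonomic $\cD$-module with regular singularities, including at infinity. The generic rank of its Fourier transform is the total dimension of its vanishing cycles at finite points. The vanishing cycles of the Fourier transform at $x=0$ are identified, together with their monodromy, with the nearby cycles of the module at $\kappa=\infty$. Finally, for a simple module with full support, the space of vanishing cycles at a regular singular point $s$ is the image of $T_s-1$.

\smallskip

Let $\wh M$ be the differential module over $\bC(t)$ generated by $\wh G$. By a \emph{constituent} we mean a Jordan--H\"older factor, and constituents are counted with multiplicities.

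\subsubsection{Lemma.}\label{Lem:Fourier}

{\it There is an injection $\bV\mapsto M$ from the non-trivial Fuchsian constituents of $\wh M$ to the constituents of $H_{\mathrm{Hdg}}\otimes\bC(x)$ with the following properties.

\smallskip

(i) The monodromy of $\bV$ at $t=0$ is unipotent. Its Jordan blocks are obtained from those of $M$ by decreasing all sizes by one.

\smallskip

(ii) The ramification defect of $\bV$ is the number of Jordan blocks of $M$ of size one.}

\proof Put $\kappa=1/t$. The map $x^d\mapsto d!\,\kappa^{-d-1}$ is an isomorphism of $\cD$-modules
\begin{align*}
\bC[[x]]\to\bC((\kappa^{-1}))/\bC[\kappa],
\end{align*}
and it sends $G$ to $t\wh G$. Hence the modules $\cD\,t\wh G\subset\bC((\kappa^{-1}))$ and $\cD\,G$ have the same constituents, apart from $\bC[\kappa]$.

The minimal extension of $\bV$ to the $\kappa$-line is one of these constituents. Its Fourier transform is simple. It is not supported at a point, since $\bV$ is Fuchsian and non-trivial. Its generic fibre $M$ is a constituent of the differential module generated by $G$, and hence of $H_{\mathrm{Hdg}}\otimes\bC(x)$.

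Write $N$ for the nilpotent operator attached to $M$. By the facts recalled above, the nearby cycles of $\bV$ at $t=0$ are identified with the image of $N$. This proves (i). It also shows that $\rk\bV=\rk N$ and that the point $t=0$ contributes $\rk N^2$ to $\rf\bV$. The other points together contribute $\rk M$. Therefore
\begin{align*}
\rf\bV-2\rk\bV=\rk M-2\rk N+\rk N^2,
\end{align*}
and the right side is the number of blocks of size one. $\blacksquare$

\subsubsection{Theorem.}\label{Th:General}

{\it Let $X$ be a Fano manifold of dimension $n$, and let $\bV$ be a non-trivial Fuchsian constituent of $\wh M$.

\smallskip

(i) The sizes of the Jordan blocks of $\bV$ at $t=0$ are at most $n$, and they all have the same parity. If they are odd, then $\bV$ is extremal.

\smallskip

(ii) At most one such constituent has a block of size $n$. If $n=2m$, its defect is at most $h^{m,m}(X)-1$.}

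\proof Let $M$ be as in Lemma~\ref{Lem:Fourier}.

\smallskip

(i) The first assertion follows from $N^{n+1}=0$ and Theorem~\ref{Th:Parity}(i). If the blocks of $\bV$ have odd size, then all blocks of $M$ have even size. So none of them has size one.

\smallskip

(ii) A block of $\bV$ of size $n$ gives a block of $M$ of size $n+1$. The operator $N^n$ has rank one on $H$, so at most one constituent of the quantum connection has such a block. For $n=2m$, Theorem~\ref{Th:Parity}(ii) shows that $M$ has at most $h^{m,m}(X)$ blocks of odd size. One of them has size $n+1$. $\blacksquare$

\subsection{Laurent polynomials.}

When $X$ has a mirror, Hodge theory provides a block of size $n$. The following lemma is essentially known (cf.\ \cite[Sec.~3]{CCGGK}). We give a proof because $f$ is not assumed to be non-degenerate with respect to its Newton polytope.

\subsubsection{Lemma.}\label{Lem:Laurent}

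{\it Let $f$ be a Laurent polynomial in $n\geq2$ variables whose Newton polytope contains a neighbourhood of the origin. Then $L_f$ is Fuchsian and its local system is semisimple. Every irreducible summand has a Jordan block of size at least $n$ at $t=0$.}

\proof Choose a vertex of the Newton polytope and a unimodular cone inside its normal cone. This gives monomial coordinates $v_1,\dots,v_n$ in which $f=v_1^{-k_1}\cdots v_n^{-k_n}g(v)$, where $g$ is a polynomial and $g(0)\neq0$. All the $k_i$ are positive, because the origin is an interior point. Let $Z$ be a smooth projective variety which contains the torus and a neighbourhood of the point $v=0$, and on which $1/f$ extends to a morphism $Z\to\bP^1$. Denote the fibres by $Z_t$. We may assume that $Z_0$ has normal crossings.

Let $\Omega=(2\pi i)^{-n}\,d\log v_1\wedge\dots\wedge d\log v_n$. The poles of $\Omega$ on $Z$ are simple, and each polar divisor defines a monomial valuation. By the assumption on the polytope, $f$ has a pole along every such divisor. So $\Omega/(1-tf)$ has a pole only along $Z_t$, and for general $t$ its residue $\omega_t$ is a holomorphic form on $Z_t$.

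Near $v=0$ multiply $v_1$ by a unit so that $1/f=v_1^{k_1}\cdots v_n^{k_n}$. Fix a small $\rho>0$. For small $t$ the period $\pi_f(t)$ is the integral of $\Omega/(1-tf)$ over the torus $|v_1|=\dots=|v_n|=\rho$. Filling this torus in the direction of $v_1$, we see that it is homologous in $Z\setminus Z_t$ to a tube over the cycle
\begin{align*}
\delta_t=\{v_1^{k_1}\cdots v_n^{k_n}=t,\ |v_2|=\dots=|v_n|=\rho\}\subset Z_t.
\end{align*}
Hence $\pi_f$ is a constant multiple of $\int_{\delta_t}\omega_t$.

The Gauss--Manin connection is regular, so $L_f$ is Fuchsian. By the minimality of $L_f$, its solutions are spanned by the analytic continuations of $\pi_f$. Thus they form a quotient of the local subsystem $\mathbb W\subset H_{n-1}(Z_t,\bC)$ generated by $\delta_t$. By Deligne's semisimplicity theorem \cite{De}, $\mathbb W$ is a semisimple direct summand.

Let $\nu$ be the logarithm of the unipotent part of the monodromy at $t=0$. After semistable reduction, $\delta_t$ is a sum of vanishing tori at points where $n$ components of the special fibre meet. The Poincar\'e duals of such tori lie in the step $W_0$ of the limit mixed Hodge structure on $H^{n-1}$, and this step is the image of $\nu^{n-1}$ (see \cite[Ch.~11]{PS}). Since $\mathbb W$ is a direct summand, $\delta_t\in\nu^{n-1}\mathbb W$. The image of $\delta_t$ in any irreducible quotient of $\mathbb W$ is non-zero, so $\nu^{n-1}\neq0$ on that quotient. $\blacksquare$

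\subsubsection{Theorem.}\label{Th:Main}

{\it Let $f$ be a mirror of a Fano manifold $X$ of dimension $n$. Then the local system of solutions of $L_f$ is irreducible and non-trivial. If $n$ is odd, it is extremal. If $n=2m$, its ramification defect is at most $h^{m,m}(X)-1$.}

\proof For $n=1$ we have $\pi_f=(1-4t^2)^{-1/2}$, and the statement is clear. Let $n\geq2$. By Lemma~\ref{Lem:Laurent}, every constituent of $\wh M$ is Fuchsian and has a Jordan block of size at least $n$ at $t=0$. In particular, it is non-trivial. By Theorem~\ref{Th:General} the size is exactly $n$ and there is only one constituent. The remaining assertions are parts (i) and (ii) of that theorem. $\blacksquare$

\subsection{Even dimension.}

The bound $h^{m,m}(X)-1$ is attained by $\bP^{2m}$ and by the blow-up of $\bP^2$ at a point. If $M$ is a direct summand of $H_{\mathrm{Hdg}}\otimes\bC(x)$, then Lemma~\ref{Lem:Fourier} and the hard Lefschetz theorem improve it to $h^{m,m}(X)-h^{m-1,m-1}(X)$. We do not know whether this sharper bound holds in general.

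\appendix

\section{Proof of Lemma \ref{Lem:Confluence}}

\subsection{The Riemann--Roch formula.}

Take $a\in H^{2j}$ and $b\in H^{2n-2k}$. The virtual Kawasaki formula \cite{To1} gives
\begin{align}\label{Eq:Kawasaki}
\int_Xb\cup S_d(q)a=\sum_g\int_{[\cM_d^g]^{\vir}}\frac{\ev_1^*b\cup\ev_2^*a\cup T_g}{1-q\,\zeta_g\,e^\psi}.
\end{align}
The sum runs over the components $\cM_d^g$ of the inertia stack, which parametrize stable maps with an automorphism $g$. The root of unity $\zeta_g$ is the eigenvalue of $g$ on $\mathcal L$. The cohomology classes $T_g$ do not depend on $a$, $b$ and $q$, and $T_1$ has constant term one. The dimension $v_g$ of $[\cM_d^g]^{\vir}$ is the dimension of the $g$-invariant part of the virtual tangent space.

\subsubsection{Lemma.}\label{Lem:Dim}

{\it We have $v_g\leq n+d-1$. The inequality is strict if $g\neq1$ and $\zeta_g=1$.}

\proof Let $\phi\colon\Sigma\to X$ be a stable map with automorphism $g$, and let $\bar d$ be the degree of the induced map $\Sigma/\langle g\rangle\to X$. The invariant part of $\chi(\Sigma,\phi^*T_X)$ has dimension $n+\bar d$.

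We root the dual tree of $\Sigma$ at the first marked point. Then each component has one incoming special point, and we call its other special points outgoing. For an orbit $\alpha$ of components, let $k_\alpha$ be its length. The stabilizer of a component in $\alpha$ acts on it through a cyclic group, whose order we denote by $m_\alpha$. Let $o_\alpha$ be the number of orbits of outgoing points on this component. If $m_\alpha>1$, the cyclic group has two fixed points, and one of them is the incoming point. We call $\alpha$ \emph{open} if $m_\alpha>1$ and the other fixed point is not special.

Count the invariant deformations of the pointed components in $\alpha$, minus their invariant infinitesimal automorphisms. The result is $o_\alpha-1$ if $\alpha$ is open, and $o_\alpha-2$ otherwise. An orbit of nodes contributes one if its stabilizer acts trivially on the smoothing parameter, and zero otherwise. In the latter case we call it \emph{unbalanced}. If there are $l$ orbits of components, then there are $l-1$ orbits of nodes, and $\sum o_\alpha=l$. Adding up, we get
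\begin{align}\label{Eq:vg}
v_g=n-1+\bar d+\#\{\text{open orbits}\}-\#\{\text{unbalanced orbits}\}.
\end{align}

To each open orbit $\alpha$ assign an orbit $\beta$ of non-contracted components which either equals $\alpha$ or lies beyond it in the tree. This is possible. Indeed, if $\alpha$ is contracted, then by stability it has outgoing points. They are moved by the stabilizer, so they are nodes carrying unmarked subtrees, and such a subtree has a non-contracted component.

Suppose that $\beta$ is assigned to $i$ open orbits. The path from the root to $\beta$ leaves each of them, except $\beta$ itself, through a point moved by the stabilizer. Therefore $k_\beta m_\beta\geq2^i\geq i+1$. Let $\bar d_\beta$ be the degree of the corresponding component of $\Sigma/\langle g\rangle$. It is positive because $X$ is Fano. Hence
\begin{align*}
d-\bar d=\sum_\beta(k_\beta m_\beta-1)\,\bar d_\beta\geq\#\{\text{open orbits}\}.
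\end{align*}
Together with \eqref{Eq:vg} this gives the inequality.

If $\zeta_g=1$, then $g$ is the identity on the root component. If also $g\neq1$, take a component closest to the root on which $g$ is not the identity. Its incoming node is fixed by $g$ and is unbalanced, so the inequality is strict. $\blacksquare$

\subsection{End of the proof.}

We must show that the product of \eqref{Eq:Kawasaki} with $\eps^{d+k-j}$ is regular at $q=1$ and has the value $\int_Xb\cup J_d(a)$ there. Expand the integrands in powers of $\psi$. The power $\psi^i$ can contribute only if $n-k+j+i\leq v_g$. By Lemma~\ref{Lem:Dim} this implies
\begin{align}\label{Eq:i}
i+1\leq d+k-j.
\end{align}
If $d+k-j\leq0$, then both \eqref{Eq:Kawasaki} and $\int_Xb\cup J_d(a)$ vanish. So assume that $d+k-j\geq1$.

The terms with $\zeta_g\neq1$ have no pole at $q=1$, and they disappear in the limit. If $\zeta_g=1$, the coefficient of $\psi^i$ is $\eps^{-i-1}(1+O(\eps))$. For $g\neq1$ the inequality \eqref{Eq:i} is then strict, and these terms disappear as well. For $g=1$ only $i=d+k-j-1$ survives, together with the constant term of $T_1$. What is left is
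\begin{align*}
\int_{[\cM_d]^{\vir}}\ev_1^*b\cup\ev_2^*a\cup\psi^{d+k-j-1}=\int_Xb\cup J_d(a).\qquad\blacksquare
\end{align*}

\begin{thebibliography}{CCGGK}
\small

\bibitem[Ab]{Ab} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Ba]{Ba} F.~Baldassarri, \emph{Differential modules and singular points of $p$-adic differential equations}, Adv. Math. 44 (1982).

\bibitem[BPS]{BPS} S.~Bai, D.~Pomerleano, P.~Seidel, \emph{$P$-adic Gamma classes and overconvergent Frobenius structures for quantum connections}, arXiv:2509.26295.

\bibitem[CCGGK]{CCGGK} T.~Coates, A.~Corti, S.~Galkin, V.~Golyshev, A.~Kasprzyk, \emph{Mirror symmetry and Fano manifolds}, European Congress of Mathematics (Krak\'ow, 2012), arXiv:1212.1722.

\bibitem[CGKS]{CGKS} T.~Coates, S.~Galkin, A.~Kasprzyk, A.~Strangeway, \emph{Quantum periods for certain four-dimensional Fano manifolds}, arXiv:1406.4891.

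\bibitem[CKP]{CKP} T.~Coates, A.~Kasprzyk, T.~Prince, \emph{Four-dimensional Fano toric complete intersections}, Proc. R. Soc. A 471 (2015), arXiv:1409.5030.

\bibitem[Cl]{Cl} D.~Clark, \emph{A note on the $p$-adic convergence of solutions of linear differential equations}, Proc. Amer. Math. Soc. 17 (1966).

\bibitem[Cr]{Cr} R.~Crew, \emph{Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[De]{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Dw]{Dw} B.~Dwork, \emph{Bessel functions as $p$-adic functions of the argument}, Duke Math. J. 41 (1974).

\bibitem[GKU]{GKU} T.~Grubb, K.~Kedlaya, J.~Upton, \emph{A cut-by-curves criterion for overconvergence of $F$-isocrystals}, arXiv:2202.03604.

\bibitem[Go]{Go} V.~Golyshev, \emph{Classification problems and mirror duality}, arXiv:math/0510287.

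\bibitem[GT]{GT} A.~Givental, V.~Tonita, \emph{The Hirzebruch--Riemann--Roch theorem in true genus-0 quantum $K$-theory}, in: Symplectic, Poisson, and noncommutative geometry, MSRI Publ. 62 (2014).

\bibitem[IMT]{IMT} H.~Iritani, T.~Milanov, V.~Tonita, \emph{Reconstruction and convergence in quantum $K$-theory via difference equation}, Int. Math. Res. Not. (2015).

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Fourier transforms and $p$-adic ``Weil II''}, Compos. Math. 142 (2006); numbering as in arXiv:math/0210149.

\bibitem[KS]{KS} P.~Koroteev, A.~Smirnov, \emph{On the quantum $K$-theory of quiver varieties at roots of unity}, preprint (2024).

\bibitem[Lee]{Lee} Y.-P.~Lee, \emph{Quantum $K$-theory I: foundations}, Duke Math. J. 121 (2004).

\bibitem[Ma]{Ma} B.~Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Birkh\"auser, 1991.

\bibitem[MR]{MR} T.~Milanov, A.~Roquefeuil, \emph{Confluence in quantum $K$-theory of weak Fano manifolds and $q$-oscillatory integrals for toric manifolds}, Adv. Math. 409 (2022).

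\bibitem[PS]{PS} C.~Peters, J.~Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem[Sa]{Sa} C.~Sabbah, \emph{Monodromy at infinity and Fourier transform}, Publ. Res. Inst. Math. Sci. 33 (1997).

\bibitem[Sm]{Sm} A.~Smirnov, \emph{Frobenius intertwiners for $q$-difference equations}, preprint (2024).

\bibitem[To1]{To1} V.~Tonita, \emph{A virtual Kawasaki--Riemann--Roch formula}, Pacific J. Math. 268 (2014).

\bibitem[To2]{To2} V.~Tonita, \emph{Twisted $K$-theoretic Gromov--Witten invariants}, Math. Ann. 372 (2018).

\end{thebibliography}

\end{document}
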